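\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The DOZZ formula in four dimensions]{Integrability of the random field Liouville equation:\\ conformal invariance and the DOZZ formula in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

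\begin{document}

\begin{abstract}
We study the Liouville equation on $\R^4$ driven by white noise, for every $\gamma\in(0,2)$. The equation is not conformally covariant. We prove that the law of its solution is nevertheless invariant under the full M\"obius group of $\R^4$, and that its restriction to a plane is two dimensional Liouville Conformal Field Theory. It follows that the three point functions of the four dimensional field are given by the DOZZ formula, and its four point functions by the Liouville bootstrap. To our knowledge this is the first interacting conformally invariant field in dimension larger than two whose structure constants are rigorously known. It is also the first proof, for an interacting model, of the conformal invariance predicted by Parisi--Sourlas supersymmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Liouville Conformal Field Theory (LCFT) entered physics with Polyakov's work on two dimensional gravity \cite{Pol}, and the wish to solve it led to the conformal bootstrap \cite{BPZ}. The basic input of the bootstrap is the three point function. For LCFT it was guessed by Dorn--Otto and by Zamolodchikov--Zamolodchikov \cite{DO,ZZ}. Kupiainen, Rhodes and Vargas \cite{KRV} proved that their guess, the DOZZ formula, holds for the probabilistic construction of \cite{DKRV}. The bootstrap was then established on the sphere by Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV}, and it has since been extended to general surfaces; see \cite{BGKRX,GRW} and the references there.

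All of this is two dimensional. The bootstrap makes sense in any dimension, and its best known recent successes are numerical results in dimension three \cite{EPPRSV}. One would like to have, beyond the plane, an interacting conformally invariant field which can be both constructed and solved. The obvious candidate is obtained by replacing the Laplacian in the Liouville action with the Paneitz operator \cite{LO}. That theory has been constructed \cite{Cer,DHKS}, but the proof of the DOZZ formula relies on differential equations which have no known counterpart for it.

Another route was suggested by Parisi and Sourlas \cite{PS}. They argued that the solution of $-\Delta\phi+V'(\phi)=\xi$ in dimension $d$, with $\xi$ a white noise, has a hidden supersymmetry. As a result its restriction to a subspace of dimension $d-2$ should be the Euclidean field with potential $V$. This dimensional reduction can fail, as it does for the random field Ising model in dimension three \cite{Imb,BK}. It was proved for regularized models by Klein, Landau and Perez \cite{KLP} and by Albeverio, De Vecchi and Gubinelli \cite{ADG1}, and for branched polymers by Brydges and Imbrie \cite{BI}. The closest rigorous results to ours are \cite{ADG2,BDV}, which obtain the reduction from four to two dimensions for \emph{massive} equations with exponential nonlinearities. At a critical point physicists expect much more. The $d$-dimensional model should be conformally invariant, with scalar structure constants inherited from dimension $d-2$. This picture was developed by Kaviraj, Rychkov and Trevisani \cite{KRT}, and Trevisani \cite{Tre} used it to propose solvable four dimensional theories. We know of no interacting model for which it has been proved.

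In this paper we prove it for the Liouville equation, in the whole subcritical range.

\subsection{The random field Liouville equation}
Let $\gamma\in(0,2)$, $\mu>0$ and $Q=\frac2\gamma+\frac\gamma2$. We consider
\begin{equation}\label{spde}
-\Delta\phi+2\pi\mu\gamma\,e^{\gamma\phi}=\sqrt{8\pi^2}\,\xi+2Q\,\Delta\ell\qquad\text{on }\R^4 .
\end{equation}
Here $\ell$ is a fixed function which behaves like $\ln|x|$ at infinity, so the last term is the usual background charge. In dimension four the solution of the linear equation is log-correlated, and $e^{\gamma\phi}$ is defined through Gaussian Multiplicative Chaos (GMC). The solutions are indexed by a constant $c$, the boundary value at infinity. As in LCFT, we give $c$ the weight $e^{-2Qc}dc$. This defines a $\sigma$-finite measure $\LL$ on distributions; the precise definition is in Section \ref{sec:main}.

A M\"obius map $\psi$ of $\R^4\cup\{\infty\}$, with local dilation factor $|\psi'|$, acts on fields by
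\begin{equation}\label{action}
\phi^\psi=\phi\circ\psi+Q\ln|\psi'| .
\end{equation}
Unless $\psi$ is a similarity, this action does not preserve the form of \eqref{spde}: the Laplacian acquires a first order term. Our main result is that it preserves $\LL$.

\subsection{The DOZZ formula}
The field $V_\alpha=e^{\alpha\phi}$ will have scaling dimension $2\Delta_\alpha$, where $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$. Conformal invariance determines its three point functions up to a constant. We will show that this constant is
\begin{equation}\label{dozz}
C^{\rm DOZZ}_\gamma(\alpha_1,\alpha_2,\alpha_3)=\Big(\pi\mu\,\frac{\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\big(\tfrac\gamma2\big)^{2-\frac{\gamma^2}2}\Big)^{\frac{2Q-\bar\alpha}{\gamma}}\frac{\Upsilon'(0)}{\Upsilon(\frac{\bar\alpha}2-Q)}\prod_{k=1}^3\frac{\Upsilon(\alpha_k)}{\Upsilon(\frac{\bar\alpha}2-\alpha_k)} .
\end{equation}
Here $\bar\alpha=\sum_k\alpha_k$, and $\Upsilon$ is the entire function given for $0<\Re z<Q$ by
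\[
\ln\Upsilon(z)=\int_0^\infty\Big((\tfrac Q2-z)^2e^{-t}-\frac{\sinh^2((\frac Q2-z)\frac t2)}{\sinh(\frac{\gamma t}4)\sinh(\frac t\gamma)}\Big)\frac{dt}t .
\]
The two dimensional theorems of \cite{KRV,GKRV} are inputs to this identification, and we do not reprove them.

\subsection{Organization of the paper}
Section \ref{sec:main} defines the model and states the results. Section \ref{sec:plan} explains the strategy. In Section \ref{sec:eq} we solve the equation, and Section \ref{sec:ibp} contains the integration by parts formula on which the paper rests. The three theorems are proved in Sections \ref{sec:red}, \ref{sec:mob} and \ref{sec:dozz}. Standard facts on the free field are collected in the appendix.

\section{Probabilistic formulation and the main results}\label{sec:main}

\subsubsection*{Conventions and notations}
We write $x=(z,y)\in\R^2\times\R^2$ and identify the plane $\Pi=\{y=0\}$ with $\C$. The ball of center $0$ and radius $R$ is $B_R$. Constants $C$ may change from line to line. We set
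\[
\Lambda(x)=\ln\frac1{|x|},\qquad K(x)=\frac{\lambda}{|x|^2},\qquad \lambda=\frac{\mu\gamma}{2\pi},
\]
and write $K\nu$ for $K*\nu$. Thus $K$ inverts $-(2\pi\mu\gamma)^{-1}\Delta$. The energy of a measure $\nu$ is $\|\nu\|_K^2=\la\nu,K\nu\ra$. We let $\cT$ be the set of compactly supported finite signed measures $\alpha$ such that the potential of their total variation under $\Lambda$ is bounded above. For $\alpha\in\cT$ we put $\cI(\alpha)=\la\alpha,\Lambda*\alpha\ra$.

\subsection{The free field and Gaussian Multiplicative Chaos}
Let $\sigma$ be the uniform probability measure on the unit circle of $\Pi$, and let $\ell=-\Lambda*\sigma$. Then $\ell$ is uniformly continuous, $\ell(x)=\ln(1+|x|)+O(1)$, and $\ell(z,0)=\ln\max(|z|,1)$. Let $X$ be the centered Gaussian field on $\R^4$ with covariance
\[
\E[X(x)X(x')]=\Lambda(x-x')+\ell(x)+\ell(x').
\]
Since $\Delta^2\Lambda=8\pi^2\delta_0$, the field $\xi=-\Delta X/\sqrt{8\pi^2}$ is a white noise. The restriction of $X$ to $\Pi$ is the Gaussian Free Field used in \cite{KRV}. We denote by $\F$ the law of
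\[
\phi_0=c+X-2Q\ell
\]
when $c$ is sampled from $2e^{-2Qc}dc$, independently of $X$.

Let $\theta_\eps$ be a mollifier and $\Lambda_\eps=\Lambda*\theta_\eps*\theta_\eps$. The chaos measure of $\phi_0$ is the limit in probability
\begin{equation}\label{gmc}
M=\lim_{\eps\to0}M_\eps,\qquad M_\eps(dx)=\exp\Big(\gamma\,\theta_\eps*\phi_0(x)-\tfrac{\gamma^2}2\Lambda_\eps(0)\Big)\,d^4x .
\end{equation}
The limit does not depend on the approximation \cite{Kah,Sha}. It has the form $M=e^{\gamma c}M_\gamma$, where $M_\gamma$ is a function of $X$ and $\E M_\gamma(dx)=e^{-4\ell(x)}d^4x$.

The same formula on $\Pi$, with $d^2z$ in place of $d^4x$, defines a measure $M^\Pi$. The LCFT measure of \cite{DKRV,KRV} is the law of $\phi_0|_\Pi$ under $e^{-\mu M^\Pi(\Pi)}\,\F$. We call it $\LL_2$.

\subsection{The interacting field}
Writing $\phi=\phi_0+u$ with $u$ vanishing at infinity, equation \eqref{spde} becomes
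\begin{equation}\label{fix}
u=-KN,\qquad N=e^{\gamma u}M .
\end{equation}
We will see in Section \ref{sec:eq} that almost surely \eqref{fix} has exactly one solution with $\|N\|_K<\infty$. We denote it by $u[M]$. It is nonpositive and subharmonic. We define
\[
\LL=\text{the law of }\phi=\phi_0+u[M]\text{ under }\F .
\]

The field can be paired with every $\alpha\in\cT$, by $\la\phi,\alpha\ra=\la\phi_0,\alpha\ra-\int K\alpha\,dN$. This pairing is continuous in the following sense. Suppose that $\alpha_j\to\alpha$ weakly, with supports in a fixed compact set, and that $\la X,\alpha_j\ra\to\la X,\alpha\ra$ in $L^2$. Then $\la\phi,\alpha_j\ra\to\la\phi,\alpha\ra$ in probability for each $c$. Indeed $N\le M$, and $K\alpha_j\to K\alpha$ in $L^1(e^{-4\ell}dx)$.

In particular $\phi$ has a restriction to $\Pi$, determined by the distribution $\phi$. Equality in law will always mean equality of the joint laws of such pairings. For $\phi^\psi$ we use measures whose support avoids the pole $\psi^{-1}(\infty)$.

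\subsection{Correlation functions}
An \emph{approximation of a point} $x$ is a family of probability measures $\rho_\eps$ supported within distance $C\eps$ of $x$ and satisfying $\Lambda*\rho_\eps\le\ln\frac1\eps+C$. Smooth mollifiers, small circles and their M\"obius images are examples. We put
\[
V_{\alpha,\eps}(x)=\exp\Big(\alpha\la\phi,\rho_\eps\ra-\tfrac{\alpha^2}2\cI(\rho_\eps)\Big),\qquad
\Big\la\prod_{k=1}^nV_{\alpha_k}(x_k)\Big\ra=\lim_{\eps\to0}\LL\Big[\prod_{k=1}^nV_{\alpha_k,\eps}(x_k)\Big].
\]
The points $x_k$ are distinct, and the weights satisfy the Seiberg bounds in the form
\begin{equation}\label{seiberg}
0<\alpha_k<Q\quad\text{for all }k,\qquad \bar\alpha:=\sum_k\alpha_k>2Q .
\end{equation}

\subsection{Statement of the main results}
All three theorems hold for every $\gamma\in(0,2)$ and $\mu>0$.

\begin{theorem}[Conformal invariance]\label{th:mob}
For every M\"obius map $\psi$ of $\R^4\cup\{\infty\}$, the field $\phi^\psi$ has the same law as $\phi$ under $\LL$.
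\end{theorem}

\begin{theorem}[Dimensional reduction]\label{th:red}
Under $\LL$, the restriction of $\phi$ to $\Pi$ has law $\LL_2$.
\end{theorem}

\begin{theorem}[Exact solution]\label{th:dozz}
Under \eqref{seiberg} the correlation functions exist, lie in $(0,\infty)$, and do not depend on the approximations. Moreover:
\begin{enumerate}
\item For every $n$ and every M\"obius map $\psi$ which is finite at the $x_k$,
\[
\Big\la\prod_kV_{\alpha_k}(\psi(x_k))\Big\ra=\prod_k|\psi'(x_k)|^{-2\Delta_{\alpha_k}}\Big\la\prod_kV_{\alpha_k}(x_k)\Big\ra .
\]
\item For all distinct $x_1,x_2,x_3\in\R^4$, with $\Delta_k=\Delta_{\alpha_k}$,
\[
\Big\la\prod_{k=1}^3V_{\alpha_k}(x_k)\Big\ra=\frac{C^{\rm DOZZ}_\gamma(\alpha_1,\alpha_2,\alpha_3)}{|x_1-x_2|^{2(\Delta_1+\Delta_2-\Delta_3)}|x_2-x_3|^{2(\Delta_2+\Delta_3-\Delta_1)}|x_1-x_3|^{2(\Delta_1+\Delta_3-\Delta_2)}} .
\]
\item Every four point function is obtained from a four point function of LCFT by (1). In particular, let $\alpha_1+\alpha_2>Q$ and $\alpha_3+\alpha_4>Q$. Let $e,x\in\R^4$ with $|e|=1$ and $0<|x|<1$, and choose $z\in\C$ with $|z|=|x|$ and $|1-z|=|e-x|$. Then
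\begin{multline*}
\lim_{x_4\to\infty}|x_4|^{4\Delta_4}\big\la V_{\alpha_1}(0)V_{\alpha_2}(x)V_{\alpha_3}(e)V_{\alpha_4}(x_4)\big\ra\\
=\int_\R C^{\rm DOZZ}_\gamma(\alpha_1,\alpha_2,Q-iP)\,C^{\rm DOZZ}_\gamma(Q+iP,\alpha_3,\alpha_4)\,|z|^{2(\Delta_{Q+iP}-\Delta_1-\Delta_2)}|\mathcal F_P(z)|^2\frac{dP}{8\pi},
\end{multline*}
where $\mathcal F_P$ is the Virasoro conformal block of central charge $1+6Q^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Restricting $\phi$ to a hyperplane gives a M\"obius invariant field on $\R^3$ with the same three and four point functions.
\end{remark}

\begin{remark}
Theorem \ref{th:mob} does not follow from Theorem \ref{th:red}, since five points of $\R^4$ do not in general lie on a two dimensional sphere. In the other direction, Theorem \ref{th:red} and Euclidean invariance alone do not determine the four point function at points which are not coplanar.
\end{remark}

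\subsection{Further work}
We do not compute the correlation functions at five or more points in general position. We make no claim of reflection positivity, which the free field $X$ already lacks. It would be interesting to derive the operator product expansion directly in four dimensions; the expected decomposition into four dimensional blocks is described in \cite{KRT,Tre}.

\section{Strategy and plan of proof}\label{sec:plan}

Two kernels enter the model. The covariance $\Lambda$ governs the noise, and the Green function $K$ governs the response to the nonlinearity. In dimension four they are related by
\begin{equation}\label{key0}
x\,K(x)=-\lambda\nabla\Lambda(x).
\end{equation}
This identity is all that we use of supersymmetry, and no anticommuting variables will appear. Gaussian integration by parts against a derivative of the field produces the kernel $\nabla\Lambda$. By \eqref{key0}, this kernel is the commutator of $K$ with a coordinate function. Moreover $\nabla\Lambda$ is odd, so the usual trace term vanishes whenever the integrand is a gradient. This is Lemma \ref{lem:ibp}, and we apply it twice.

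For Theorem \ref{th:red} we damp the interaction by $e^{-\kappa|y|^2}$ and insert a compensating exponential weight. This device comes from \cite{KLP,ADG1}. The lemma shows that the resulting expectation does not depend on $\kappa$. The limits $\kappa\to0$ and $\kappa\to\infty$ give $\LL$ and $\LL_2$.

For Theorem \ref{th:mob} we note that a M\"obius map preserves the free field but replaces $K$ by $h^{-1}Kh$, with $h=|\psi'|$. To first order in a special conformal transformation, this changes $K$ by its commutator with a linear function. The lemma turns the first variation into the integral of a total derivative. The remainder must be controlled uniformly in the regularization. The maximum principle and the convexity of the nonlinearity bound it by the first power of the chaos mass, and this is what allows us to reach every $\gamma<2$.

\section{The equation with measure data}\label{sec:eq}

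Let $\cH=\{U\in L^4(\R^4):\nabla U\in L^2\}$, with $\|U\|^2=(2\pi\mu\gamma)^{-1}\int|\nabla U|^2$. We use quasi-continuous versions of its elements. We recall from \cite{FOT} that a positive measure $\nu$ of finite energy charges no polar set, that $K\nu\in\cH$, and that $\la K\nu,w\ra_\cH=\int w\,d\nu$ for $w\in\cH$. Let $T_r=e^{r^2\Delta/2}$ and $K_\eps=T_\eps KT_\eps$, so that $K_0=K$.

\subsection{Existence, comparison and stability}
We allow a weight $h$, which will be needed for Theorem \ref{th:mob}.

\begin{lemma}\label{lem:exist}
Let $\nu$ be a positive measure which charges no polar set. Let $h>0$ be bounded away from zero on bounded sets, with $\int h^2d\nu<\infty$. Let $\eps\ge0$, and assume $h=1$ if $\eps>0$. The functional
\[
\cE(U)=\tfrac12\|U\|^2+\gamma^{-1}\int h^2e^{\gamma T_\eps U/h}\,d\nu
\]
has a unique minimizer $U\in\cH$. It satisfies $U\le0$ and $\|U\|^2\le2\gamma^{-1}\int h^2d\nu$. The function $v=T_\eps U$ is the unique solution of finite energy of
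\begin{equation}\label{veq}
v=-K_\eps N,\qquad N=he^{\gamma v/h}\nu .
\end{equation}
For $\eps=0$ we write $v=v[\nu,h]$ and $u[\nu]=v[\nu,1]$. Moreover:
\begin{enumerate}
\item If $\nu'\le\nu$, then $v[\nu,h]\le v[\nu',h]\le v[\nu,h]+K(h(\nu-\nu'))$.
\item Let $\cE'$ be another such functional, with minimizer $U'$. If $|\cE-\cE'|\le\eta$ at $U$ and at $U'$, then $\|U-U'\|^2\le2\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functional is strictly convex and coercive. It is lower semicontinuous by Fatou's lemma, since a convergent sequence in $\cH$ has a subsequence converging outside a polar set. So the minimizer exists and is unique. Replacing $U$ by $\min(U,0)$ does not increase $\cE$, whence $U\le0$. The norm bound follows from $\cE(U)\le\cE(0)$.

The Euler--Lagrange equation is \eqref{veq}. If $v,v'$ are two solutions, then
\[
\la N-N',K_\eps(N-N')\ra=-\int(v-v')\,d(N-N')\le0,
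\]
because $N$ is increasing in $v$. This gives uniqueness.

For (1), write $v,v',N,N'$ for the two solutions and let $w=(v-v')^+$. On $\{w>0\}$ we have $N\ge N'$. Hence $\|w\|^2=-\int w\,d(N-N')\le0$, that is $v\le v'$. It follows that $N-N'\le he^{\gamma v/h}(\nu-\nu')\le h(\nu-\nu')$, and we apply $K$. The inequalities hold at every point, since a potential is the limit of its averages over small balls.

For (2), add the inequalities $\cE(U')\ge\cE(U)+\frac12\|U-U'\|^2$ and $\cE'(U)\ge\cE'(U')+\frac12\|U-U'\|^2$.
\end{proof}

\subsection{Application to the chaos measure}
From now on $\theta_\eps$ is the radial Schwartz function with Fourier transform
\begin{equation}\label{theta}
\hat\theta_\eps(k)=\big((1+\eps^2|k|^2)\,e^{-\eps^2|k|^2}\big)^{1/2}.
\end{equation}
We write $M_0=M$. In this subsection $c$ is fixed. The next lemma is a form of the Besov regularity of GMC (compare \cite{HKK}), and it is where the condition $\gamma<2$ enters.

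\begin{lemma}\label{lem:equi}
Let $B$ be a ball. There are $\delta>0$ and random variables $Y_\eps(r)$, with $\E Y_\eps(r)\le Cr^\delta$ uniformly in $\eps\in[0,1]$ and $r\in(0,1]$, such that
\[
\Big|\int_B(g-T_rg)\,dM_\eps\Big|\le Y_\eps(r)\qquad\text{for all }g\in\cH\text{ with }|g|\le1,\ \|\nabla g\|_2\le1 .
\]
Almost surely $M$ charges no polar set.
\end{lemma}

\begin{proof}
Fix $1<q<\min(2,4/\gamma^2)$ and let $q'>2$ be its conjugate exponent. Interpolating between $L^2$ and $L^\infty$ gives $\|g-T_rg\|_{q'}\le Cr^{2/q'}$. By \eqref{A1},
\[
\E\|T_r(1_BM_\eps)\|_q\le Cr^{-\gamma^2(q-1)/2}.
\]
Put $r_j=2^{-j/2}r$. Then $T_{r_j}g-T_{r_{j-1}}g=T_{r_j}(g-T_{r_j}g)$. Summing over $j\ge1$ and using H\"older's inequality, we obtain the bound for continuous $g$, with
\[
Y_\eps(r)=C\sum_{j\ge1}r_j^{2/q'}\|T_{r_j}(1_BM_\eps)\|_q,\qquad\delta=(q-1)\Big(\frac2q-\frac{\gamma^2}2\Big)>0 .
\]
Let $E\subset B$ be compact and polar. There are smooth $g_j$ with $0\le g_j\le1$, $g_j=1$ on $E$ and $\|g_j\|\to0$. Then $T_rg_j\to0$ uniformly, so $M(E)\le Y_0(r)$ for every $r$. Hence almost surely $M(E)=0$ for all such $E$. Finally $T_rg\to g$ outside a polar set for every $g\in\cH$, so the bound extends to all $g$.
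\end{proof}

By \eqref{A3} the measure $M$ is almost surely finite. So Lemma \ref{lem:exist} applies, and $u[M]$ is well defined.

\begin{proposition}\label{prop:conv}
Let $v_\eps$ solve \eqref{veq} with $\nu=\chi M_\eps$, in either of the following cases:
\begin{enumerate}
\item[(a)] the kernel is $K$, $\chi\ge0$ is smooth with compact support, and $h$ is smooth and positive near that support;
\item[(b)] the kernel is $K_\eps$, $h=1$, and $\chi=g(z)e^{-\kappa|y|^2}$ with $0\le g\in C_c^\infty(\R^2)$ and $\kappa>0$.
\end{enumerate}
Then $\la v_\eps,\alpha\ra\to\la v[\chi M,h],\alpha\ra$ in probability as $\eps\to0$, for every $\alpha\in\cT$.
\end{proposition}

\begin{proof}
The norms of the minimizers are bounded in probability. By Lemma \ref{lem:exist}(2), they converge in $\cH$ provided the functionals converge uniformly on $\{U\le0,\ \|U\|\le R\}$ for each $R$. On this set the region $|x|>L$ contributes at most $C\int_{|x|>L}\chi\,dM_\eps$. The expectation of this bound is small for large $L$, uniformly in $\eps$. We may therefore assume that $\chi$ is supported in a ball $B$.

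Let $w=\chi h^2e^{\gamma U/h}$. Let $w_\eps=w$ in case (a) and $w_\eps=\chi e^{\gamma T_\eps U}$ in case (b). As $U\le0$, these functions and the $L^2$ norms of their gradients are bounded by a constant $C_R$. Also $\|w_\eps-w\|_2\le C_R\,\eps$. By Lemma \ref{lem:equi},
\[
\Big|\int w_\eps\,dM_\eps-\int w\,dM\Big|\le C_R\big(Y_\eps(r)+Y_0(r)\big)+\Big|\int_BT_rw_\eps\,dM_\eps-\int_BT_rw\,dM\Big| .
\]
For fixed $r$ the functions $T_rw$ form a bounded equicontinuous family, and $\|T_r(w_\eps-w)\|_\infty\to0$ uniformly in $U$. So the last term tends to zero in probability, uniformly in $U$. Letting $r\to0$ proves that the minimizers converge.

Applying the Laplacian, we see that the measures $N_\eps$ in \eqref{veq} converge vaguely in probability. In case (b) we have $\la v_\eps,\alpha\ra=-\int K_\eps\alpha\,dN_\eps$, and $K_\eps\alpha\to K\alpha$ in $L^1(e^{-4\ell}dx)$. Case (a) is the same with $K$ in place of $K_\eps$. Since $\E N_\eps\le Ce^{-4\ell}dx$, we conclude by approximating $K\alpha$ in this space by continuous functions with compact support.
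\end{proof}

\section{An integration by parts formula}\label{sec:ibp}

The choice \eqref{theta} makes \eqref{key0} survive the regularization. Indeed $\hat K_\eps=4\pi^2\lambda e^{-\eps^2|k|^2}|k|^{-2}$ and $\hat\Lambda_\eps=8\pi^2\hat\theta_\eps^2|k|^{-4}$. Differentiating the first expression gives
\begin{equation}\label{key}
(b\cdot x)\,K_\eps(x)=-\lambda\,\partial_b\Lambda_\eps(x),\qquad b\in\R^4,
\end{equation}
where $\partial_b=b\cdot\nabla$. For the rest of this section $\eps>0$, and $Z=\theta_\eps*\phi_0$ is the regularized free field.

\subsection{Test functionals}
A \emph{test functional} is a function
\[
F(\phi)=F_0(\la\phi,f_0\ra,\dots,\la\phi,f_k\ra),
\]
where $F_0\in C_c^\infty(\R^{k+1})$, $f_j\in\cT$, and $f_0$ is a probability measure.

If $u\le0$, then $F(Z+u)$ and all its derivatives vanish outside an event $A_\eps=\{\la Z,f_0\ra\ge-c_0\}$, where $c_0$ depends only on $F_0$. We can write $\la Z,f_0\ra=c+W_\eps$ with $W_\eps$ Gaussian. Its mean, its variance and its covariance with $\theta_\eps*X(x)$ are bounded uniformly in $\eps$ and $x$. Integrating first over $c$, which is possible as $\gamma<2Q$, we get
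\begin{equation}\label{first}
\F(A_\eps)\le C,\qquad\F\big[1_{A_\eps}M_\eps(dx)\big]\le C(1+|x|)^{-4}d^4x,
\end{equation}
uniformly in $\eps\in[0,1]$. Here $\eps=0$ stands for the unregularized field. For the same reason $\F(A_\eps\cap\{|c|>R\})\to0$ as $R\to\infty$, uniformly in $\eps$. Hence, for bounded functionals vanishing outside $A_\eps$, convergence in probability for each $c$ implies convergence of the $\F$-integrals.

\subsection{The formula}
For a differentiable functional $H$ of $Z$, let $DH$ be the measure such that $\delta H=\la DH,\delta Z\ra$. If $m$ is a measure valued functional, then $Dm$ is a measure on $\R^4\times\R^4$.

\begin{lemma}\label{lem:ibp}
Let $H$ be a scalar $C^1$ functional of $Z$, and let $m$ be a measure valued $C^1$ functional such that $Dm$ is symmetric. Assume that the total variations of $Hm$, $H|\nabla Z|m$, $m\otimes DH$ and $HDm$ are at most $1_{A_\eps}(1+e^{\gamma c})Y$, where $Y$ is a function of $X$ with moments of all orders. Then, for $b\in\R^4$,
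\begin{equation}\label{ibp}
\F\big[H\,\la m,\partial_bZ\ra\big]=\F\big[\la m,\partial_b\Lambda_\eps*DH\ra\big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_\eps=\theta_\eps*\ell$. The Gaussian variable $\partial_bZ(x)$ has mean $-2Q\,\partial_b\ell_\eps(x)$. Its covariance with $Z(x')$ is $\partial_b\Lambda_\eps(x-x')+\partial_b\ell_\eps(x)$. We apply Gaussian integration by parts to $Hm(dx)$ at fixed $c$.

The part $\partial_b\ell_\eps(x)$ of the covariance does not depend on $x'$, so it contributes $\partial_c(H\la m,\partial_b\ell_\eps\ra)$. After integration against $e^{-2Qc}dc$ this becomes $2QH\la m,\partial_b\ell_\eps\ra$, which cancels the contribution of the mean. There are no boundary terms, by the growth assumption.

The part $\partial_b\Lambda_\eps$ contributes the right hand side of \eqref{ibp} and the term
\[
\F\Big[H\iint\partial_b\Lambda_\eps(x-x')\,Dm(dx,dx')\Big].
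\]
This term vanishes, because $\partial_b\Lambda_\eps$ is odd and $Dm$ is symmetric.
\end{proof}

\subsection{Linearization}
In both cases of Proposition \ref{prop:conv} with $h=1$, the regularized model reads
\begin{equation}\label{model}
\phi=Z+u,\qquad u=-\tilde Kn,\qquad n=\chi\,e^{\gamma\phi-\frac{\gamma^2}2\Lambda_\eps(0)},
\end{equation}
where $\tilde K$ is $K$ or $K_\eps$. We also view $n$ as a multiplication operator. Since $\tilde K$ is positive definite, $1+\gamma\tilde Kn$ is invertible. We put
\[
\cG=(1+\gamma\tilde Kn)^{-1}\tilde K,\qquad\cR=(1+\gamma\tilde Kn)^{-1}=1-\gamma\cG n .
\]
The kernel $\cG$ is symmetric, and $0\le\cG\le\tilde K$ as quadratic forms. By the implicit function theorem $\phi$ depends smoothly on $Z$ and on the parameters, with $\delta\phi=\cR\,\delta Z$. So if $H$ is a function of $\phi$ with derivative $H'$, then
\begin{equation}\label{chain}
DH=\cR^*H',\qquad\cR^*=1-\gamma n\cG .
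\end{equation}

\section{Proof of Theorem \ref{th:red}}\label{sec:red}

Let $F$ be a test functional whose measures $f_j$ are supported in $\Pi$. Fix $g\in C_c^\infty(\R^2)$ with $0\le g\le1$. Consider the model \eqref{model} with $\tilde K=K_\eps$ and $\chi=g(z)e^{-\kappa|y|^2}$, and put
\[
H=F(\phi)\exp\Big(-\frac{\mu\kappa}\pi\int n\Big).
\]

\begin{proposition}\label{prop:kappa}
For fixed $\eps>0$, the integral $\F[H]$ does not depend on $\kappa\in(0,\infty)$.
\end{proposition}

\begin{proof}
Differentiating \eqref{model} gives $\partial_\kappa\phi=\cG(|y|^2n)$. Therefore
\begin{equation}\label{dk}
\partial_\kappa H=\la|y|^2n,\cG H'\ra-\frac\mu\pi H\int(1-\kappa|y|^2)\,n .
\end{equation}
Let $y_1,y_2$ be the transverse coordinates and $\partial_1,\partial_2$ the corresponding derivatives. We apply Lemma \ref{lem:ibp} in the direction $y_a$ with
\[
m_a=\cR^*(y_an)=D\Big(\gamma^{-1}\int y_an\Big).
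\]
As $m_a$ is a gradient, $Dm_a$ is symmetric. Explicitly, $Dm_a=\gamma\cR^*m_a\cR$.

Let us check the integrability assumption. We have $|\cG(x,x')|\le K_\eps(0)$. So each quantity in Lemma \ref{lem:ibp}, and also \eqref{dk}, is bounded by
\[
1_{A_\eps}\;p\Big(\int n\Big)\,e^{-\frac{\mu\kappa}\pi\int n}\Big(1+\int(1+|y|^2+|\nabla Z|^2)\,n\Big)
\]
for some polynomial $p$. The exponential absorbs the polynomial, and $n\,dx\le\chi M_\eps$. This gives the required bound, locally uniformly in $\kappa$.

\smallskip\noindent\emph{The left hand side of \eqref{ibp}.}
We have $\partial_an=\gamma n\,\partial_a\phi-2\kappa y_an$. Differentiating $Z=\phi+K_\eps n$ gives $\cR\,\partial_aZ=\partial_a\phi-2\kappa\,\cG(y_an)$. Since $\int y_a\partial_an=-\int n$, we get
\begin{equation}\label{lhs}
\sum_a\la m_a,\partial_aZ\ra=-\frac2\gamma\int(1-\kappa|y|^2)\,n-2\kappa\sum_a\la y_an,\cG(y_an)\ra .
\end{equation}

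\smallskip\noindent\emph{The right hand side of \eqref{ibp}.}
By \eqref{key}, convolution with $\partial_a\Lambda_\eps$ is the operator $-\lambda^{-1}[y_a,K_\eps]$. Taking the commutator of $y_a$ with the identity $\cG=K_\eps-\gamma K_\eps n\cG$ gives
\[
\cR\,[y_a,K_\eps]\,\cR^*=[y_a,\cG].
\]
The derivative of $F$ is supported in $\{y=0\}$, and $\mu\gamma/\pi=2\lambda$. Hence $y_aH'=-2\lambda\kappa H\,y_an$. Using \eqref{chain},
\begin{align}
\sum_a\la m_a,\partial_a\Lambda_\eps*DH\ra&=-\frac1\lambda\sum_a\la y_an,[y_a,\cG]H'\ra\nonumber\\
&=-\frac1\lambda\la|y|^2n,\cG H'\ra-2\kappa H\sum_a\la y_an,\cG(y_an)\ra.\label{rhs}
\end{align}

When we insert \eqref{lhs} and \eqref{rhs} in \eqref{ibp}, the terms $\la y_an,\cG(y_an)\ra$ cancel. As $2\lambda/\gamma=\mu/\pi$, what remains says that \eqref{dk} has zero integral under $\F$.
\end{proof}

Let $\kappa\to\infty$ with $\eps$ fixed. Then $\int n\to0$, so $u\to0$ uniformly. Also $\frac\kappa\pi\int n\to\int g\,dM^\Pi_\eps$, where $M^\Pi_\eps$ is the approximation \eqref{gmc} on $\Pi$. Hence, for every $\kappa$,
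\[
\F[H]=\F\Big[F(Z)\,e^{-\mu\int g\,dM^\Pi_\eps}\Big].
\]
On the other hand, \eqref{first} gives
\[
\big|\F[H]-\F[F(\phi)]\big|\le C\kappa\int g(z)(1+|x|)^{-4}d^4x\le C_g\,\kappa,
\]
uniformly in $\eps$. We now let $\eps\to0$ and use Proposition \ref{prop:conv}(b). This yields
\[
\Big|\F\big[F(\phi_0+u[\chi M])\big]-\F\big[F(\phi_0)\,e^{-\mu\int g\,dM^\Pi}\big]\Big|\le C_g\,\kappa .
\]

Finally let $\kappa\to0$ and then $g\uparrow1$. By Lemma \ref{lem:exist}(1), $0\le u[\chi M]-u[M]\le K((1-\chi)M)$. The pairing of the last function with the total variation of $f_j$ tends to zero in probability. We obtain\[
\LL[F]=\F\big[F(\phi_0)e^{-\mu M^\Pi(\Pi)}\big]=\LL_2[F].
\]
Both measures are finite on the sets $\{|\la\phi,f_0\ra|\le R\}$, so test functionals determine them. \qed

\section{Proof of Theorem \ref{th:mob}}\label{sec:mob}

\subsection{Change of frame}
Let $\psi$ be a M\"obius map and $h=|\psi'|$. Let $\phi_0'$ be sampled from $\F$, with chaos measure $M'$, and put $\phi_0=(\phi_0')^\psi$. By Lemma \ref{lem:free}, $\phi_0$ also has law $\F$, and its chaos measure $M$ satisfies $M'=\psi_*(h^2M)$. Recall that
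\begin{equation}\label{dist}
|\psi(x)-\psi(x')|^2=h(x)h(x')|x-x'|^2 .
\end{equation}
Changing variables in \eqref{fix}, we see that $v=h\cdot(u[M']\circ\psi)$ solves \eqref{veq} with $\nu=M$ and $\eps=0$. The change of variables preserves the energy. Therefore
\begin{equation}\label{frame}
\LL[F(\phi^\psi)]=\F\big[F(\phi_0+h^{-1}v[M,h])\big].
\end{equation}
If $h$ is constant, then $h^{-1}v[M,h]=u[M]$. So $\LL$ is invariant under similarities. It remains to treat the special conformal maps
\[
\psi_b(x)=\frac{x-|x|^2b}{1-2b\cdot x+|b|^2|x|^2},\qquad|\psi_b'(x)|=\frac1{1-2b\cdot x+|b|^2|x|^2}.
\]

\begin{proposition}\label{prop:small}
Let $F$ be a test functional with $f_j\in C_c^\infty(\R^4)$. Then, as $b\to0$,
\[
\LL[F(\phi^{\psi_b})]-\LL[F(\phi)]=O\big(|b|^2\ln\tfrac1{|b|}\big).
\]
\end{proposition}

This implies the theorem. Fix $b$ and take the $f_j$ supported away from the line $\R b$. The maps $\psi_{sb}$, $s\in\R$, form a group which preserves the complement of this line. So $F_s(\phi)=F(\phi^{\psi_{sb}})$ is a test functional of the same kind for each $s$. Applying the proposition to $F_s$, we see that $s\mapsto\LL[F_s]$ has derivative zero everywhere. Hence $\LL[F(\phi^{\psi_b})]=\LL[F(\phi)]$. Functions supported away from a line are dense, in the sense of the continuity property of Section \ref{sec:main}. So the identity extends to all test functionals supported away from the pole.

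\subsection{Proof of Proposition \ref{prop:small}}
Let $h=|\psi_b'|$ and $L=1/(8|b|)$. Let $\chi(x)=\chi_0(x/L)$, where $0\le\chi_0\le1$ is smooth, supported in $B_1$, and equal to $1$ on $B_{1/2}$. On $B_L$ we have $\frac34\le h\le\frac43$, and
\begin{equation}\label{k}
k:=h-1=2b\cdot x+O(|b|^2|x|^2).
\end{equation}
Fix $f\in C_c^\infty(\R^4)$ with $f\ge|f_j|$ for all $j$. Then $Kf\le C(1+|x|)^{-2}$. We take $b$ so small that $f$ is supported in $B_{L/2}$. All constants below are independent of $b$ and $\eps$.

\subsubsection*{Step 1: cutting off the interaction}
By Lemma \ref{lem:exist}(1) and \eqref{first}, replacing $M$ by $\chi M$ changes the right hand side of \eqref{frame} by at most
\[
C\int_{|x|>L/2}|x|^{-6}h(x)\,d^4x\le CL^{-2}\le C|b|^2 .
\]
The pole of $h$ causes no difficulty, because $h(x)=|b|^{-2}|x-b/|b|^2|^{-2}$ is locally integrable. The same bound holds with $h$ replaced by $1$.

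For $s\in[0,1]$ put $h_s=1+sk$, and
\[
v_s=v[\chi M_\eps,h_s],\qquad u_s=v_s/h_s,\qquad\Phi_\eps(s)=\F[F(Z+u_s)] .
\]
By Proposition \ref{prop:conv}(a), it suffices to prove that
\begin{equation}\label{goal}
\limsup_{\eps\to0}|\Phi_\eps(1)-\Phi_\eps(0)|\le C|b|^2\ln L .
\end{equation}
We write $S=1+M_\eps(B_L)$. By \eqref{first}, $\F[1_{A_\eps}S]\le C\ln L$.

\subsubsection*{Step 2: the second derivative}
We drop the index $s$ from $u$ and $v$, and denote $s$-derivatives by dots. Let $n$ be the density of $\chi e^{\gamma u}M_\eps$, and let $\cG=(1+\gamma Kn)^{-1}K$. This is the Green function of $-(2\pi\mu\gamma)^{-1}\Delta+\gamma n$. The maximum principle and the resolvent identity give the pointwise inequalities
\begin{equation}\label{max}
0\le\cG\le K,\qquad\gamma\int\cG(x,x')n(x')\,d^4x'\le1,\qquad\gamma\,\cG n\cG\le\gamma Kn\cG\le K .
\end{equation}
Differentiating \eqref{veq} twice gives
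\begin{equation}\label{dots}
\dot v=-\cG\big[(1-\gamma u)\,k\,n\big],\qquad\ddot v=-\gamma^2\,\cG\big[h_s^{-1}(\dot v-uk)^2n\big].
\end{equation}
By Jensen's inequality and the second bound in \eqref{max}, $\dot v^2\le C\,\cG[(1+u^2)k^2n]$. We insert this in $\ddot v$ and use the first and third bounds in \eqref{max}. This gives
\[
\la f,\dot v^2\ra+\la f,|\ddot v|\ra\le C\int Kf\,(1+u^2)\,k^2\,n\le C|b|^2S .
\]
For the last inequality, note that $(1+u^2)e^{\gamma u}$ is bounded for $u\le0$ and that $k^2Kf\le C|b|^2$ on $B_L$.

Lemma \ref{lem:exist} also gives $\la f,|v|\ra^2\le\|f\|_K^2\|v\|^2\le CS$. On the support of $f$ we have $|k|\le C|b|$, and
\[
\dot u=\frac{\dot v-uk}{h_s},\qquad\ddot u=\frac{\ddot v-2k\dot u}{h_s}.
\]
Therefore $\la f,|\dot u|\ra^2+\la f,|\ddot u|\ra\le C|b|^2S$, and so
\begin{equation}\label{second}
\sup_{s\in[0,1]}|\Phi_\eps''(s)|\le C|b|^2\ln L .
\end{equation}

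\subsubsection*{Step 3: the first derivative}
At $s=0$ we are in the model \eqref{model} with $\tilde K=K$. Since $Kn=-u$, the first equation in \eqref{dots} gives
\[
\dot u=-\cG[(1-\gamma u)kn]-ku=\cR\,[k,K]\,n .
\]
The middle expression shows that the remainder in \eqref{k} contributes at most $C|b|^2S$ to $\la f,|\dot u|\ra$. For the linear part of $k$ we use \eqref{key0} and \eqref{chain}, and the fact that $\partial_b\Lambda$ is odd. We obtain
\begin{equation}\label{firstder}
\Phi_\eps'(0)=2\lambda\,\F\big[\la n,\partial_b\Lambda*DF\ra\big]+O(|b|^2\ln L).
\end{equation}

Next we replace $\Lambda$ by $\Lambda_\eps$. The Fourier transform of $\partial_b(\Lambda-\Lambda_\eps)$ is bounded by $C|b|\eps$ times that of $K$. Also $\|n\|_K^2\le CS$, and $\|DF\|_K\le\|F'\|_K\le C1_{A_\eps}$. So the replacement costs at most $C|b|\eps\ln L$.

We now apply Lemma \ref{lem:ibp} with $H=F$ and $m=n$. The derivative $Dn=\gamma n\cR=\gamma n-\gamma^2n\cG n$ is symmetric. By \eqref{max}, the total variations of $Dn$ and $DF$ are at most $2\gamma\int n$ and $C$ respectively. So the integrability assumption holds, and
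\[
\F\big[\la n,\partial_b\Lambda_\eps*DF\ra\big]=\F\big[F\,\la n,\partial_bZ\ra\big].
\]
We have $\la n,\partial_bu\ra=-\la n,\partial_bK*n\ra=0$, since $\partial_bK$ is odd and locally integrable. Hence
\[
\la n,\partial_bZ\ra=\la n,\partial_b\phi\ra=-\frac1\gamma\int\partial_b\chi\;e^{\gamma u}\,dM_\eps .
\]
The function $\partial_b\chi$ is bounded by $C|b|/L$ and supported in $B_L\setminus B_{L/2}$. By \eqref{first}, the integral of this term against $F\,d\F$ is $O(|b|^2)$.

Thus $\limsup_{\eps\to0}|\Phi_\eps'(0)|\le C|b|^2\ln L$. Together with \eqref{second} this proves \eqref{goal}. \qed

\section{Proof of Theorem \ref{th:dozz}}\label{sec:dozz}

For a positive measure $\alpha$ of total mass $|\alpha|$, put
\[
W_\alpha=\exp\big(\gamma(\Lambda*\alpha+|\alpha|\,\ell)\big).
\]
If $\alpha\in\cT$, the Cameron--Martin theorem and a translation of $c$ give
\begin{equation}\label{cm}
\LL\big[e^{\la\phi,\alpha\ra}\big]=2e^{\cI(\alpha)/2}\int_\R e^{(|\alpha|-2Q)c}\;\E\Big[\exp\big\la u[e^{\gamma c}W_\alpha M_\gamma],\alpha\big\ra\Big]\,dc .
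\end{equation}
We first control the integrand for large $c$. Let $u^c=u[e^{\gamma c}M_\gamma]$. By Lemma \ref{lem:exist}(1), it is nonincreasing in $c$.

\begin{lemma}\label{lem:decay}
Let $a>0$ and $R>0$. There are $\delta>0$ and $C$ such that
\[
\E\,e^{au^c(x)}\le Ce^{-(a-2Q+\delta)c}\qquad\text{for all }c\ge0,\ x\in B_R .
\]
\end{lemma}

\begin{proof}
Fix $p>\max(a,2Q)$. Let $s_x$ be the uniform probability measure on the unit sphere around $x$. It is an average of images of $\sigma$ under isometries. By Jensen's inequality, Euclidean invariance and Theorem \ref{th:red},
\[
\LL\big[e^{p\la\phi,s_x\ra}\big]\le\LL_2\big[e^{p\la\phi,\sigma\ra}\big]=2\int e^{(p-2Q)c}\,\E\big[e^{-\mu M^\Pi(\Pi)}\big]\,dc .
\]
The last integral is finite, because GMC has negative moments of all orders.

The function $W_{ps_x}$ is bounded, uniformly in $x\in B_R$. So \eqref{cm} and Lemma \ref{lem:exist}(1) give
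\[
\int e^{(p-2Q)c}\,\E\,e^{p\la u^c,s_x\ra}\,dc\le C .
\]
By monotonicity in $c$, $\E\,e^{p\la u^c,s_x\ra}\le Ce^{-(p-2Q)c}$. As $u^c$ is subharmonic, $u^c(x)\le\la u^c,s_x\ra$. Jensen's inequality now gives the claim, with $\delta=2Q(1-a/p)$.
\end{proof}

\subsection{Existence of the correlation functions}
Let $\rho_{k,\eps}$ approximate $x_k$. Put $\alpha_\eps=\sum_k\alpha_k\rho_{k,\eps}$ and $\alpha=\sum_k\alpha_k\delta_{x_k}$. We will show that
\begin{equation}\label{formula}
\Big\la\prod_kV_{\alpha_k}(x_k)\Big\ra=2\prod_{j<k}|x_j-x_k|^{-\alpha_j\alpha_k}\int_\R e^{(\bar\alpha-2Q)c}\;\E\Big[\exp\Big(\sum_k\alpha_k\,u[e^{\gamma c}W_\alpha M_\gamma](x_k)\Big)\Big]dc .
\end{equation}
The Wick factors cancel the diagonal terms of $\cI(\alpha_\eps)$ in \eqref{cm}. So we only need to pass to the limit in the integral over $c$.

We have $W_{\alpha_\eps}\to W_\alpha$ away from the $x_k$, and $C^{-1}\le W_{\alpha_\eps}\le CW_\alpha$. The bound $\alpha_k<Q$ is equivalent to
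\begin{equation}\label{seib2}
2+\gamma\alpha_k<4+\tfrac{\gamma^2}2 .
\end{equation}
By \eqref{A2} and \eqref{A3}, it follows that $\int(1+K(x_k-x))W_\alpha(x)\,M_\gamma(dx)<\infty$ almost surely. In particular $W_{\alpha_\eps}M_\gamma\to W_\alpha M_\gamma$ in total variation. Fix $c$. By Lemma \ref{lem:exist}(2), the corresponding measures $N_\eps$ converge to $N$ as distributions. They converge weakly too, since they are dominated by a multiple of $W_\alpha M_\gamma$.

Consider now $\int K\rho_{k,\eps}\,dN_\eps$. At distance more than $2C\eps$ from $x_k$, we have $K\rho_{k,\eps}\le4K(x_k-\cdot)$. This gives uniform integrability in that region. The ball $B$ of center $x_k$ and radius $2C\eps$ contributes at most
\[
Ce^{\gamma c}\,\eps^{-\gamma\alpha_k}\int_BK\rho_{k,\eps}\,dM_\gamma .
\]
Since $\int_BK\rho_{k,\eps}\,d^4x\le C\eps^2$, this tends to zero in probability, by \eqref{seib2} and \eqref{A2} with $p$ small. Hence $\int K\rho_{k,\eps}\,dN_\eps\to KN(x_k)<\infty$ in probability. The expectation in \eqref{cm} thus converges for each $c$, to a positive limit.

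For $c\le0$ the integrand in \eqref{cm} is at most $e^{(\bar\alpha-2Q)c}$. For $c\ge0$ we use $W_{\alpha_\eps}\ge C^{-1}$, the comparison principle and Jensen's inequality for the probability measure $\alpha_\eps/\bar\alpha$. Lemma \ref{lem:decay} with $a=\bar\alpha$ then bounds the integrand by $Ce^{-\delta c}$. Dominated convergence proves \eqref{formula}, and shows that its right hand side lies in $(0,\infty)$.

\subsection{Identification}
By \eqref{dist}, $\cI(\psi_*\rho)=\cI(\rho)-\la\ln|\psi'|,\rho\ra$ for a probability measure $\rho$. So $V_{\alpha,\eps}(x)$, evaluated on $\phi^\psi$ with the approximation $\rho_\eps$, equals
\[
\exp\big(2\Delta_\alpha\la\ln|\psi'|,\rho_\eps\ra\big)
\]
times $V_{\alpha,\eps}(\psi(x))$, evaluated on $\phi$ with the approximation $\psi_*\rho_\eps$. Statement (1) now follows from Theorem \ref{th:mob}.

If all the points lie in $\Pi$, we take for $\rho_{k,\eps}$ circles in $\Pi$. By Theorem \ref{th:red}, the correlation function is then that of LCFT, with the normalization of \cite{KRV}. Any three or four points of $\R^4$ lie on a plane or on a round two dimensional sphere. So a M\"obius map sends them into $\Pi$.

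Statement (2) follows from (1) and the main theorem of \cite{KRV}. That theorem says that under \eqref{seiberg} the three point function of LCFT is given by the formula in (2).

For (3), note that a rotation sends $0,x,e$ to $0,z,1\in\Pi$. By (1), the limit as $x_4\to\infty$ exists and does not depend on the direction. The formula is then \cite[Theorem 1.1]{GKRV}, which states it for LCFT when $\alpha_k<Q$, $\alpha_1+\alpha_2>Q$ and $\alpha_3+\alpha_4>Q$. The measure in \cite{GKRV} is half of ours, and the integral there runs over $P>0$. \qed

\section{Appendix}

\subsection{M\"obius invariance of the free field}

\begin{lemma}\label{lem:free}
The measure $\F$ is invariant under \eqref{action}. If $\phi_0=(\phi_0')^\psi$, then the chaos measures satisfy $M'=\psi_*(|\psi'|^2M)$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\alpha\in\cT$ have total mass $2Q$. By the Cameron--Martin theorem, $e^{\la\phi_0,\alpha\ra}\F$ equals $2e^{\cI(\alpha)/2}$ times the law of $X+\Lambda*\alpha+c$, where $c$ is now sampled from Lebesgue measure. This identity, for a single $\alpha$, determines $\F$.

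Let $h=|\psi'|$ and let $\alpha$ be supported away from the pole. By \eqref{dist}, $X\circ\psi$ and $X$ have the same law modulo constants, and
\[
\tfrac12\cI(\psi_*\alpha)+Q\la\ln h,\alpha\ra=\tfrac12\cI(\alpha),\qquad(\Lambda*\psi_*\alpha)\circ\psi+Q\ln h=\Lambda*\alpha+\text{const}.
\]
Since $\la\phi_0^\psi,\alpha\ra=\la\phi_0,\psi_*\alpha\ra+Q\la\ln h,\alpha\ra$, the law of $\phi_0^\psi$ satisfies the same identity as $\F$.

For the second claim, we compute $M$ with a mollifier $\rho_\eps$ and $M'$ with $\psi_*\rho_\eps$, which is allowed by \cite{Sha}. The Wick exponentials differ by the factor $h^{\gamma Q-\gamma^2/2}=h^2$ in the limit, and the Jacobian of $\psi$ is $h^4$.
\end{proof}

\subsection{Chaos estimates}
The following bounds are standard consequences of Kahane's convexity inequality \cite{Kah,RV}. They hold for fixed $c$, uniformly over balls $B$ of radius $r\le1$ contained in a fixed bounded set.

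For $1<q<8/\gamma^2$ and $\eps\in[0,1]$,
\begin{equation}\label{A1}
\E\big[M_\eps(B)^q\big]\le Cr^{4q-\gamma^2q(q-1)/2}.
\end{equation}
For $0<p<1$, $g\ge0$ and $R\ge1$,
\begin{align}
\E\Big[\Big(\int_Bg\,dM_\gamma\Big)^p\Big]&\le Cr^{\gamma^2p(1-p)/2}\Big(\int_Bg\,d^4x\Big)^p,\label{A2}\\
\E\big[M_\gamma(B_{2R}\setminus B_R)^p\big]&\le CR^{-\gamma^2p(1-p)/2}.\label{A3}
\end{align}
To obtain the last two, one compares $X$ on $B$, or on the annulus, with a rescaled copy of $X$ plus an independent Gaussian constant. The variance of this constant is $\ln\frac1r$ in the first case and $\ln R$ in the second.

Summing \eqref{A3} over dyadic $R$ shows that $M_\gamma(\R^4)<\infty$ almost surely. Summing \eqref{A2} over dyadic $r$, with $p$ small, shows that $|x-x_0|^{-\beta}$ is almost surely $M_\gamma$-integrable near a given point $x_0$ when $\beta<4+\gamma^2/2$.

\end{document}
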